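\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cay}{Cay}

\title{The isomorphism problem for lattices\\ in products of hyperbolic graphs: an algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The isomorphism problem is solvable for groups that act properly and cocompactly on a finite product of locally finite hyperbolic graphs. In particular, it is solvable for cocompact lattices in products of trees. Generators for the automorphism group of such a group can also be computed.
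\end{abstract}

\section{Introduction}

\begin{theorem}[Sela \cite{Se}, Dahmani--Groves \cite{DGr2}, Dahmani--Guirardel \cite{DG}]\label{t:hyp}
The isomorphism problem is solvable for hyperbolic groups.
\end{theorem}

An action on a connected locally finite graph is \emph{geometric} if it has finite vertex stabilizers and finitely many orbits of vertices. Hyperbolic groups are the groups that act geometrically on one hyperbolic graph. Let $\C$ be the class of groups that act geometrically on a Cartesian product $X_1\times\dots\times X_k$ of hyperbolic graphs, respecting the product structure. The factors may be permuted. Our main result is:

\begin{theorem}\label{t:main}
There is an algorithm which, given finite presentations of two groups in $\C$, decides whether the groups are isomorphic. There is also an algorithm which, given a finite presentation of $G\in\C$, produces a finite generating set of $\Aut(G)$.
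\end{theorem}

Neither the graphs nor their number is part of the input. Torsion is allowed, and there is no assumption of irreducibility or on the local actions.

Our starting point is the paper of Diao and Feighn \cite{DF}, who compute the Grushko decomposition of a finite graph of finite rank free groups by working in a product of trees. They ask how much more can be computed, and point to Miller's theorem \cite{Mi} that isomorphism is undecidable in their class. Miller's groups are free-by-free, so they act on locally finite trees with finitely generated free stabilizers. So do the torsion-free cocompact lattices in $\Aut(T_1)\times\Aut(T_2)$, where $T_1$ and $T_2$ are locally finite trees. These lattices include Wise's non-residually finite groups \cite{Wi} and the simple groups of Burger and Mozes \cite{BM}. For them the answer is the opposite of Miller's.

\begin{corollary}
The isomorphism problem is solvable for cocompact lattices in finite products of locally finite trees. Homotopy equivalence is decidable for finite cube complexes whose universal covers are products of trees.
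\end{corollary}

The class $\C$ also contains the cocompact lattices in products of locally finite hyperbolic buildings. Cocompactness matters: isomorphism is undecidable for finitely presented subgroups of products of hyperbolic groups \cite{BBMS}.

Apart from Theorem~\ref{t:hyp}, which we use and do not reprove, the closest earlier results are rigidity theorems. For irreducible lattices in products of trees with sufficiently transitive local actions, isomorphisms are induced by isometries \cite{BMZ}, and this settles the problem for those lattices. For general lattices in products of CAT(0) spaces, isomorphisms extend to certain ambient locally compact groups \cite{CM}. Such a statement gives no bound on the size of an isomorphism. Indeed, groups in $\C$ may have infinitely many outer automorphisms. The main difficulty is that the group induced on a factor is usually not discrete, so the algorithms for hyperbolic groups do not apply to it.

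The proof has three steps. The first is a pigeonhole argument. Suppose that two generating sets of a group can be joined by a sequence of small changes, through presentations whose size stays below a computable bound. The sequence may be extremely long, but whenever a presentation recurs we can cut out a loop by applying an automorphism. This bounds the size of some isomorphism.

The second step, which is the main one, constructs such sequences for one factor. Let $H$ be a totally disconnected hyperbolic group containing a cocompact lattice $\Lambda$. We join any two $H$-graphs through $H$-graphs of computably bounded size (Theorem~\ref{t:factor}). Every move is $H$-equivariant, and every bound is computed in the discrete group $\Lambda$. The moves come from Bowditch's JSJ tree when $\Lambda$ has one end, and from slides when it has infinitely many. Slides between finitely many types of splitting were used for isomorphism problems by Forester \cite{Fo} and in \cite[Section 7]{DG}.

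The third step applies this to each factor in turn. The product theorem of Kapovich, Kleiner and Leeb \cite{KKL} matches the factors of two actions. The lattice $\Lambda$ for one factor is the stabilizer of a vertex in the product of the others.

Section~\ref{s:alg} states the algorithm and contains the first step. Sections~\ref{s:hyp}--\ref{s:many} contain the second step and Section~\ref{s:final} the third. The appendix explains how to recover an action from a presentation.

\section{The algorithm}\label{s:alg}

All graphs other than Bass--Serre trees are connected and locally finite. In each statement an integer $n$ bounds the data. A quantity is \emph{bounded} if it is at most $f(n)$, where $f$ is a \emph{computable} function that depends on nothing else. A positive number is \emph{bounded below} if its inverse is bounded. We freely replace $n$ by a bounded number, but do so only a bounded number of times in succession.

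\subsection{Markings}

A \emph{marking} of a group $G$ is a finite generating tuple $A$. It has \emph{size at most $n$} if it has at most $n$ entries and $G$ has a presentation on $A$ with relators of length at most $n$. Two markings are \emph{$n$-close} if every entry of each is a word of length at most $n$ in the other. An \emph{$n$-chain} is a finite sequence of markings of size at most $n$ in which consecutive terms are $n$-close. A \emph{bounded chain} is an $m$-chain with $m$ bounded. The number of terms is not restricted.

For example, if $A$ has size at most $n$, then a bounded chain joins it to any conjugate $gAg^{-1}$: conjugate by the successive prefixes of a word for $g$.

\begin{lemma}\label{l:pigeon}
If $A$ and $A'$ are joined by an $n$-chain, then $\alpha(A')$ is boundedly close to $A$ for some $\alpha\in\Aut(G)$.
\end{lemma}

\begin{proof}
Take a shortest $n$-chain $A=A_0,\dots,A_m$ that ends in the $\Aut(G)$-orbit of $A'$. Suppose that $i<j$ and that $A_i$ and $A_j$ have the same number of entries and satisfy the same relations of length at most $n$. Then $\beta(A_j)=A_i$ for some automorphism $\beta$, and $A_0,\dots,A_i,\beta(A_{j+1}),\dots,\beta(A_m)$ is a shorter chain. Hence $m$ is bounded, and $A_m$ is $n^m$-close to $A$.
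\end{proof}

\subsection{Frames}

A hyperbolic graph is \emph{non-elementary} if its boundary has more than two points. The next definition separates the non-elementary factors from the flat ones. When all factors are non-elementary, one can take $L=1$.

\begin{definition}
Let $A$ be a marking of $G$ of size at most $n$. A \emph{frame of size at most $n$} for $(G,A)$ consists of the following.
\begin{enumerate}
\item A normal subgroup $L\cong\Z^r$, with $r\le n$, and a basis of $L$ consisting of words of length at most $n$. In this basis $G$ acts on $L$ through a finite group of matrices with entries of absolute value at most $n$.
\item A map $c\colon G\to L\otimes\Q$ that is the identity on $L$ and satisfies $c(gh)=c(g)+g\cdot c(h)$. For each entry $a$ of $A$, the coordinates of $c(a)$ have absolute value at most $n$.
\item An action of $G/L$ on a product $X_1\times\dots\times X_k$, with $0\le k\le n$, respecting the product structure. Each $X_i$ is non-elementary, $n$-hyperbolic and of valence at most $n$. There are at most $n$ orbits of vertices, and vertex stabilizers have order at most $n$. Some orbit map from $\Cay(G/L,A)$ is an $(n,n)$-quasi-isometry.
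\end{enumerate}
\end{definition}

\begin{proposition}\label{p:find}
Given a finite presentation $\langle A\mid R\rangle$ of a group $G\in\C$, one can solve its word problem and find an $n$ such that $(G,A)$ has a frame of size at most $n$.
\end{proposition}

This is proved in the appendix. The following refined form of Theorem~\ref{t:main} is proved in Section~\ref{s:final}.

\begin{theorem}\label{t:main2}
If two markings of a group have frames of size at most $n$, then they are joined by a bounded chain.
\end{theorem}

\subsection{The steps}

\begin{description}
\item[Step 0] Input presentations $\langle A\mid R\rangle$ and $\langle A'\mid R'\rangle$ of groups in $\C$.
\item[Step 1] Solve both word problems, and find $n$ such that both marked groups have frames of size at most $n$.
\item[Step 2] Compute the closeness bound $N=N(n)$ given by Theorem~\ref{t:main2} followed by Lemma~\ref{l:pigeon}.
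\item[Step 3] Consider every way of assigning words of length at most $N$ in $A'$ to the entries of $A$, and words of length at most $N$ in $A$ to the entries of $A'$. Answer yes if and only if some assignment defines mutually inverse homomorphisms.
\end{description}

\section{Hyperbolic groups}\label{s:hyp}

\subsection{From graphs to markings}

A graph is \emph{$n$-simply connected} if it becomes simply connected when all loops of length at most $n$ are filled. An $n$-hyperbolic graph is boundedly simply connected.

Two graphs $X,X'$ with actions of the same group are \emph{$n$-close} if there is a non-empty invariant set $C\subset X\times X'$ of pairs of vertices such that
\[
d(x,y)\le n\,d(x',y')+n\qquad\text{and}\qquad d(x',y')\le n\,d(x,y)+n
\]
for all $(x,x'),(y,y')\in C$. We call $C$ a \emph{correspondence}. Our actions will have boundedly many orbits, so the projections of $C$ are boundedly dense. In particular, closeness is transitive up to a bounded change of constant.

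\begin{lemma}\label{l:marking}
Consider actions of a group $\Gamma$ on $n$-simply connected graphs $X$ of valence at most $n$, with at most $n$ orbits of vertices and with vertex stabilizers of order at most $n$. For a vertex $x$, let $A(X,x)$ list the elements moving $x$ at most $2n+1$. This is a marking of bounded size, and the orbit map from its Cayley graph is a quasi-isometry with bounded constants. If $X$ and $X'$ are $n$-close, then any $A(X,x)$ and $A(X',x')$ are joined by a bounded chain.
\end{lemma}

\begin{proof}
The first assertions are given by the usual proofs of the \v Svarc--Milnor lemma and of the quasi-isometry invariance of finite presentability \cite[I.8]{BH}. Replacing $x$ by $gx$ conjugates the marking. Moving $x$ a distance at most $n$ replaces it by a boundedly close one. We may therefore take $(x,x')$ in the correspondence, and then the two markings are boundedly close.
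\end{proof}

\subsection{Known algorithms}

We use the following results on discrete hyperbolic groups.

\begin{description}
\item[(H1)] Given $n$, one can compute a finite list of presentations of hyperbolic groups that includes a presentation of every marked group with at most $n$ generators and $n$-hyperbolic Cayley graph. Indeed, such a group has a Dehn presentation of bounded size. Papasoglu's procedure \cite{Pa} halts only on presentations of hyperbolic groups, and the stage at which it halts is bounded in terms of the size and the linear isoperimetric constant.

\item[(H2)] Given hyperbolic groups with finite lists of finite tuples $\tau_j$ and $\tau_j'$, one can decide whether some isomorphism takes each $\tau_j$ to a conjugate of $\tau_j'$. One can compute generators of the group $\Aut(\Gamma;\tau)$ of automorphisms preserving the conjugacy class of each $\tau_j$ \cite[Theorem 4]{DG}.

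\item[(H3)] Given generators of a quasiconvex subgroup, one can compute constants for which its inclusion is a quasi-isometric embedding \cite{Ka}.

\item[(H4)] One can compute a splitting over finite groups whose vertex groups are finite or one-ended (Gerasimov; see \cite{DGr1} and \cite[Section 7]{DG}).

\item[(H5)] Let $\Lambda$ be one-ended, with boundary not a circle. Then $\Lambda$ acts with finite quotient on Bowditch's tree \cite{Bo}. Edge stabilizers are two-ended and vertex stabilizers are quasiconvex. Each vertex is determined by the limit set of its stabilizer, and the action extends, without inversions, to all homeomorphisms of $\partial\Lambda$. A vertex is \emph{two-ended}, \emph{hanging Fuchsian} or \emph{rigid}.

At a hanging Fuchsian vertex there are infinitely many edges, with pairwise disjoint limit sets. They have a cyclic order, which homeomorphisms of $\partial\Lambda$ respect up to reversal. A rigid vertex group is non-elementary and has no splitting over a finite or two-ended group relative to its edge groups. Its outer automorphism group relative to its edge groups is therefore finite \cite[Section 3]{DG}.

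One can decide whether $\partial\Lambda$ is a circle and, if it is not, compute this splitting and the types of its vertices \cite{Ba}.
\end{description}

By (H1), \emph{any number that an algorithm computes from a presentation of a hyperbolic group is bounded on markings with at most $n$ entries and $n$-hyperbolic Cayley graph}, provided we use the presentations on the list. This is how the other results will be applied.

One consequence is needed below. Given two rigid vertex groups as in (H5), one can list, up to inner automorphisms, all isomorphisms between them that match the conjugacy classes of edge groups. A two-ended group has finite outer automorphism group, so there are finitely many choices for the restrictions to the edge groups, up to conjugacy. These can be listed. For each choice, (H2) decides whether an isomorphism exists and gives generators for the finite group of outer automorphisms by which two such isomorphisms differ. This finite group can be enumerated because simultaneous conjugacy is decidable.

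\begin{lemma}\label{l:relative}
Let $\tau_1,\dots,\tau_m$ be at most $n$ tuples in a group $\Gamma$, each with at most $n$ entries. Consider markings with at most $n$ entries and $n$-hyperbolic Cayley graph, in which each $\tau_j$ is conjugate to a tuple of words of length at most $n$. Any two such markings $A,A'$ are joined by a bounded chain whose terms have the same properties with a bounded constant.
\end{lemma}

\begin{proof}
Record such a marking by a presentation from (H1) together with words for the conjugates of the $\tau_j$. For each pair of possible records, use (H2) to find an isomorphism if there is one. For each record, compute generators of its automorphism group. All of these have bounded size.

We obtain $\psi\in\Aut(\Gamma;\tau)$ such that $A_0=\psi(A')$ is boundedly close to $A$. We also obtain a symmetric generating set of $\Aut(\Gamma;\tau)$ whose members take $A_0$ to boundedly close markings. Write $\psi^{-1}=\alpha_1\cdots\alpha_s$ in these generators. The markings $\alpha_1\cdots\alpha_t(A_0)$, for $0\le t\le s$, form a bounded chain from $A_0$ to $A'$. Each is the image of $A'$ under an element of $\Aut(\Gamma;\tau)$, so each has the required properties.
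\end{proof}

\section{Models}\label{s:models}

\emph{In Sections~\ref{s:models}--\ref{s:many}, $H$ is a locally compact group with a bi-invariant Haar measure $\mu$, and $\Lambda$ is a cocompact lattice in $H$. We assume that $\mu(\Lambda\backslash H)\le n$ and that finite subgroups of $\Lambda$ have order at most $n$.} These assumptions pass to an open subgroup $J$, with the lattice $\Lambda\cap J$.

A \emph{model} for $H$ is a graph on which $H$ acts with compact open vertex stabilizers and finitely many orbits of vertices. It has \emph{size at most $n$} if it is $n$-simply connected, has valence at most $n$ and at most $n$ orbits of vertices, and satisfies $1/n\le\mu(H_x)\le n$ for every vertex $x$. A model is \emph{good} if it has bounded size and is boundedly hyperbolic. A \emph{bounded chain of models} is a finite sequence of models of bounded size in which consecutive terms are boundedly close.

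For a compact open subgroup $U$ we have
\begin{equation}\label{e:covol}
\mu(\Lambda\backslash H)=\sum_{\Lambda hU}\frac{\mu(U)}{|\Lambda\cap hUh^{-1}|}.
\end{equation}
Hence $\Lambda$ has boundedly many orbits on any model of bounded size, and Lemma~\ref{l:marking} applies to its action.

\begin{lemma}\label{l:basic}
Let $X$ be a good model.
\begin{enumerate}
\item Every compact subgroup of $H$ has an orbit of bounded diameter, and hence has bounded measure. A compact normal subgroup moves every vertex a bounded distance.
\item Every term of a bounded chain of models starting at $X$ is good.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take a quasi-center of a finite orbit. Balls of bounded radius have bounded cardinality, which gives the bound on measure. The displacement of a normal subgroup is constant on each $H$-orbit, and there are boundedly many orbits.

For (2), let $Y$ be a term of the chain. By Lemma~\ref{l:marking}, the markings $A(X,x)$ and $A(Y,y)$ of $\Lambda$ are joined by a bounded chain. By Lemma~\ref{l:pigeon}, their Cayley graphs are quasi-isometric with bounded constants. So $Y$ is boundedly hyperbolic.
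\end{proof}

Given boundedly many subsets $\Sigma_j\subset H$, call a good model \emph{admissible} if, for each $j$, there is a vertex that is moved a bounded distance by all elements of $\Sigma_j$. For compact subgroups $\Sigma_j$ this is automatic, by Lemma~\ref{l:basic}(1).

\begin{lemma}\label{l:discrete}
Suppose that $H$ has a compact normal subgroup $W$ with $\mu(W)$ bounded below. Then any two admissible models are joined by a bounded chain of admissible models.
\end{lemma}

\begin{proof}
The group $W$ is open, so $\Gamma=H/W$ is discrete. Let $X$ be admissible, with at most $n$ orbits of vertices, and let $A$ list the image in $\Gamma$ of $\{h: d(x,hx)\le 2n+1\}$. Since $W$ moves $x$ a bounded distance, the preimage of $A$ has bounded measure. So $A$ has boundedly many entries. The graph $\Cay(\Gamma,A)$ is a model for $H$ that is boundedly close to $X$, and is therefore admissible. In particular, the image of each $\Sigma_j$ is a set of bounded cardinality, which we order as a tuple $\tau_j$. Apply Lemma~\ref{l:relative} to the markings obtained from the two models, and take the Cayley graphs of the terms of the chain.
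\end{proof}

Suppose that $H$ has a two-ended model. Then $H$ has a compact open normal subgroup $W(H)$ with quotient $\Z$ or $D_\infty$ \cite{Ab}. Let $t$ generate the translation subgroup of the quotient. In the dihedral case, also choose a reflection $a$. Let $\Sigma(H)$ be the preimage of $\{1,t^{\pm1}\}$ or of $\{1,t^{\pm1},a\}$ respectively. If $H$ is compact, put $W(H)=\Sigma(H)=H$. In these two cases we call $H$ \emph{elementary}. The set $\Sigma(H)$ generates $H$ and does not depend on a model.

\begin{lemma}\label{l:elementary}
Let $X$ be a good model for an elementary group $H$. Then $\mu(W(H))$ is bounded below, and $\Sigma(H)$ moves some vertex of $X$ a bounded distance.
\end{lemma}

\begin{proof}
The compact case follows from Lemma~\ref{l:basic}(1). In the two-ended case, a vertex stabilizer has image of order at most two in $H/W(H)$, which gives the first claim.

As in the preceding proof, $X$ now gives a marking $A$ of $H/W(H)$ of bounded size. By Reidemeister--Schreier, $\langle t\rangle$ has a marking of bounded size whose entries have bounded $A$-length. Regarded as integers, these entries form a primitive vector spanning the kernel of a bounded integer matrix. So they are bounded, and $t$ has bounded $A$-length. The preimage of $\{1,t^{\pm1}\}$ is invariant under conjugation, so it moves every vertex a bounded distance. In the dihedral case, choose a vertex that is moved a bounded distance by the compact preimage of $\langle a\rangle$.
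\end{proof}

\begin{lemma}\label{l:upgrade}
If two non-elementary good models are boundedly close as $\Lambda$-graphs, then they are boundedly close as $H$-graphs.
\end{lemma}

\begin{proof}
Orbit maps identify the two boundaries $H$-equivariantly. A $\Lambda$-invariant correspondence $C$ gives a quasi-isometry with bounded constants that induces the same identification. Consider the set of pairs $(x,x')$ such that $x$ and $x'$ are quasi-centers of the same triple of distinct boundary points. This set is non-empty and $H$-invariant. By stability of quasi-geodesics it lies within bounded distance of $C$. It is therefore a correspondence with bounded constant.
\end{proof}

\section{Operations on models}\label{s:ops}

In this section $S$ is a tree with at least one edge, on which $H$ acts without inversions. Edge stabilizers are assumed to be open and elementary. For one edge $e$ in each orbit, fix $W_e=W(H_e)$ and $\Sigma_e=\Sigma(H_e)$. Admissibility for a vertex group $H_v$ refers to conjugates of these sets $\Sigma_e$, one in the stabilizer of a representative of each $H_v$-orbit of edges at $v$.

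\subsection{Assembling}

Suppose that $S$ has boundedly many orbits of edges and that each $\mu(W_e)$ is bounded below. Choose an admissible model $X_v$ for one vertex group in each orbit, and induce these to an action of $H$ on the disjoint union $\bigsqcup_{v\in S}X_v$. For each representative edge $e$, with endpoints $u$ and $v$, choose vertices $p_e\in X_u$ and $q_e\in X_v$ that $\Sigma_e$ moves a bounded distance. Join $hp_e$ to $hq_e$ for all $h\in H$. We call the result an \emph{assembly} over $S$, and the new edges \emph{bridges}.

\begin{lemma}\label{l:assembly}
An assembly is a model of bounded size. Two assemblies over $S$ are joined by a bounded chain if, for each vertex $v$, their models for $H_v$ are joined by a bounded chain of admissible models.
\end{lemma}

\begin{proof}
An assembly is connected. The bounds on vertex orbits and vertex stabilizers come from the $X_v$. The stabilizer of the bridge $p_eq_e$ contains a subgroup of bounded index in $W_e$, so its measure is bounded below. This bounds the valence.

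For $s\in\Sigma_e$, the bridges $p_eq_e$ and $s(p_eq_e)$ are opposite sides of a loop of bounded length whose other sides lie in $X_u$ and $X_v$. Fill all translates of these loops, and all short loops in the vertex models. Since $\Sigma_e$ generates $H_e$, a path that goes from $X_u$ into $X_v$ and returns directly to $X_u$ can now be homotoped into $X_u$. Since $S$ is a tree, every loop can be homotoped into one vertex model, where it is trivial. So the assembly has bounded size.

For the second claim, first keep the vertex models fixed and let $p_e,p_e'$ be two choices of attaching vertex. Geodesics with nearby endpoints fellow travel, so $\Sigma_e$ moves every vertex of a geodesic $[p_e,p_e']$ a bounded distance. Move the attaching vertex along this geodesic one edge at a time. Consecutive assemblies have the same vertices, and each edge of one joins vertices at distance at most two in the other. Hence any two choices of attaching vertices give assemblies joined by a bounded chain.

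Next replace $X_v$ by a boundedly close admissible model $X_v^*$. Use the correspondence to choose attaching vertices in $X_v^*$ and its translates that match the old ones up to bounded distance. The translates of this correspondence, together with the identity on the other vertex models, show that the two assemblies are boundedly close.

Now follow the given chains, one orbit of vertices at a time. After each replacement, move the attaching vertices to those provided by admissibility of the new term. The constants therefore do not accumulate along the chain.
\end{proof}

\subsection{Cutting}

\begin{lemma}\label{l:cut}
Let $X$ be a good model. Suppose that a subtree $S(x)\subset S$ with at most $n$ vertices is assigned equivariantly to each vertex $x$ of $X$, and that
\begin{enumerate}
\item $S(x)$ meets $S(y)$ whenever $x$ and $y$ are adjacent; and
\item for each edge $e$, the set $Y_e=\{x: e\subset S(x)\}$ is non-empty and $n$-quasiconvex.
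\end{enumerate}
Then $X$ is boundedly close to an assembly over $S$. The model $X_v$ has vertex set $Y_v=\{x:v\in S(x)\}$, and its inclusion in $X$ is a quasi-isometric embedding with bounded constants.
\end{lemma}

\begin{proof}
Consider a path in $X$ between points of $Y_v$, and a maximal subpath outside $Y_v$. By (1), the trees $S(x)$ along the subpath all lie in one component of $S\setminus\{v\}$. Let $e$ be the edge joining that component to $v$. Again by (1), the vertices just before and just after the subpath lie in $Y_e\subset Y_v$. It follows from (2) that $Y_v$ is $n$-quasiconvex.

For a vertex or edge $\sigma$ of $S$, form a graph $X_\sigma$ on $Y_\sigma$ by joining points at distance at most $2n+1$ in $X$. It is connected and quasi-isometrically embedded with bounded constants. The pairs $(\sigma,x)$ with $x\in Y_\sigma$ fall into boundedly many $H$-orbits, and $H_\sigma\cap H_x$ has bounded index in $H_x$. Thus $S$ has boundedly many orbits of edges, and $X_\sigma$ is a good model for $H_\sigma$.

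By Lemma~\ref{l:elementary}, $\mu(W_e)$ is bounded below and $\Sigma_e$ moves some $x_e\in Y_e$ a bounded distance. So the $X_v$ are admissible. Form an assembly $Z$ using the two copies of $x_e$ as $p_e$ and $q_e$.

The projection $Z\to X$ is equivariant, onto on vertices, and Lipschitz with bounded constant. Conversely, let $x\in Y_v$ and $y\in Y_w$ with $d(x,y)\le1$. Travel from $v$ to $w$ first in $S(x)$ and then in $S(y)$, crossing at most $2n$ edges. Every point of $Y_e$ is at bounded distance from $H_ex_e$, so each crossing can be made along a bounded path in $Z$. Hence the copy of $x$ in $X_v$ and the copy of $y$ in $X_w$ are at bounded distance in $Z$. The graph of the projection is the required correspondence.
\end{proof}

\section{One end}\label{s:one}

\begin{proposition}\label{p:one}
If $\Lambda$ is one-ended, then any two good models $X,X'$ are joined by a bounded chain.
\end{proposition}

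\begin{proof}
\emph{The circle.} Suppose first that $\partial\Lambda$ is a circle. The kernel $W$ of the action of $H$ on the circle is compact. A vertex stabilizer is a compact group whose image in $\Aut(X)$ is profinite. A compact group of circle homeomorphisms is conjugate into $O(2)$, so the stabilizer acts on the circle through a finite group. Thus $W$ is open. By the convergence group theorem \cite{Tu,Ga,CJ}, $H/W$ is a discrete cocompact group of isometries of the hyperbolic plane. Its orbifold Euler characteristic is at most $-1/84$.

The image of $\Lambda$ has a bounded number $m$ of generators, so its Euler characteristic is at least $1-m$. Its index in $H/W$ is therefore at most $84m$, and $\mu(\Lambda\backslash H)\le 84m\,\mu(W)$. By \eqref{e:covol}, $\mu(\Lambda\backslash H)$ is bounded below. Hence so is $\mu(W)$, and Lemma~\ref{l:discrete} applies.

\medskip
\emph{Cutting along the JSJ tree.} Otherwise let $S$ be Bowditch's tree. The group $H$ acts on it by (H5). Suppose that $S$ has an edge. For each edge $e$, let $\gamma_e\subset X$ be the union of the geodesics joining the two limit points of $\Lambda_e$. Put
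\[
E(x,R)=\{e: d(x,\gamma_e)\le R\}.
\]
This definition is $H$-equivariant.

Apply (H5) to the marking $A(X,x)$ of $\Lambda$. The output has bounded size. It gives representatives $e_j$ of the $\Lambda$-orbits of edges, and elements $g_j\in\Lambda_{e_j}$ of infinite order and bounded length. By (H3), $\gamma_{e_j}$ is at bounded Hausdorff distance from $\langle g_j\rangle x$. Thus $E(x,R_0)$ is non-empty for a bounded $R_0$. Moreover, for bounded $R$, each edge of $E(x,R)$ is $\lambda e_j$ for some $\lambda\in\Lambda$ of bounded length. The entries of the marking are bounded words in the generators of the computed graph of groups. So any two such edges are joined in $S$ by a path of bounded length, again made of edges $\lambda e_j$ with $\lambda$ of bounded length. Therefore the convex hull of $E(x,R)$ has bounded size, and its edges lie in $E(x,R')$ for a bounded $R'$. These bounds hold for every $x$.

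Let $S(x)$ be the convex hull of $E(x,R_0+1)$. If $y$ is adjacent to $x$, then both $S(x)$ and $S(y)$ contain $E(x,R_0)$. The set $Y_e$ contains $\gamma_e$ and lies in a bounded neighborhood of it, so it is boundedly quasiconvex. The group $H_e$ is closed and meets $H_x$ in a subgroup of finite index when $x\in Y_e$. Hence it is open. It is elementary because it acts cocompactly on a neighborhood of $\gamma_e$. By Lemma~\ref{l:cut}, $X$ is boundedly close to an assembly over $S$ with vertex models $X_v$.

The same argument applies to $X'$, with the same tree $S$, and gives vertex models $X_v'$. By Lemma~\ref{l:assembly}, it remains to join $X_v$ to $X_v'$ by a bounded chain of admissible models.

\medskip
\emph{Two-ended vertices.} Here Lemmas~\ref{l:elementary} and \ref{l:discrete} apply.

\medskip
\emph{Hanging Fuchsian vertices.} Let $W$ be the kernel of the action of $H_v$ on the edges at $v$. It is closed and preserves a set of four boundary points, so it is compact. Let $e$ be an edge at $v$. A subgroup of index at most two in $W(H_e)$ preserves the cyclic order at $v$. It fixes $e$, so it preserves a linear order on the remaining edges. It has finite orbits, being compact, and so it fixes them all. Thus $\mu(W)\ge\mu(W(H_e))/2$, which is bounded below. Lemma~\ref{l:discrete} applies again.

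\medskip
\emph{Rigid vertices.} Translate $x$ by an element of $\Lambda$ so that $v$ is one of the representative vertices in the splitting computed from $A(X,x)$. The output includes a marking $B$ of $\Lambda_v$. The set $Y_v$ contains $\gamma_e$ for every edge $e$ at $v$, so it passes within bounded distance of $x$. The group $\Lambda_v$ has boundedly many orbits on $X_v$. By (H3), $\Cay(\Lambda_v,B)$ and $X_v$ are therefore boundedly close as $\Lambda_v$-graphs. In the same way we get a marking $B'$ from $X'$.

The identity of $\Lambda_v$ is an isomorphism between two computed rigid vertex groups, and it matches their conjugacy classes of edge groups. We saw in Section~\ref{s:hyp} that all such isomorphisms can be listed up to inner automorphisms. Doing this for every pair of presentations in (H1) shows that a conjugate of $B'$ is boundedly close to $B$. Conjugate markings have equivariantly isomorphic Cayley graphs. So $X_v$ and $X_v'$ are boundedly close as $\Lambda_v$-graphs, and by Lemma~\ref{l:upgrade} also as $H_v$-graphs. They form a chain with two terms.

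Finally, if $S$ is a single vertex, then that vertex is rigid, and the last argument applies with $X_v=X$ and $X_v'=X'$.
\end{proof}

\section{Infinitely many ends}\label{s:many}

A tree with a group action is \emph{reduced} if, whenever an edge has the same stabilizer as one of its endpoints, its two endpoints lie in one orbit.

\begin{lemma}\label{l:ends}
Suppose that $\Lambda$ has infinitely many ends. Then every good model $X$ is boundedly close to an assembly over a reduced tree $S$ in which each $H_e$ is compact and each $\Lambda_v$ is finite or one-ended.
\end{lemma}

\begin{proof}
A \emph{cut} is a set of vertices joined to its complement by finitely many edges. These edges form its \emph{coboundary}. Apply (H4) to $A(X,x)$. The edges of the resulting $\Lambda$-tree define cuts of the Cayley graph with coboundaries of bounded size. These cuts separate any two ends, since the vertex groups have at most one end. Passing to $X$, we obtain a bounded $m$ such that any two ends of $X$ are separated by a cut with at most $m$ coboundary edges.

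By Dicks--Dunwoody \cite[Theorem II.2.20]{DD}, the Boolean ring generated by all such cuts is generated by an $H$-invariant nested family of them, each connected and with connected complement. This family still separates any two ends.

The coboundary of a cut in the family has bounded diameter. Otherwise it could be split into two non-empty parts so far apart that no loop of length at most $n$ meets both, where $X$ is $n$-simply connected. Every such loop, and hence every loop, would cross the first part an even number of times. But both sides of the cut are connected, so some loop crosses it exactly once. It follows that each edge of $X$ lies in boundedly many coboundaries from the family.

Let $S$ be the structure tree of the family \cite[Chapter II]{DD}. There is an equivariant map $\pi$ from vertices of $X$ to vertices of $S$, such that the edges between $\pi(x)$ and $\pi(y)$ correspond to the cuts separating $x$ from $y$. Subdivide $S$ to remove inversions. Let $S(x)$ be the convex hull of the images of $x$ and its neighbors. This has bounded size. The set $Y_e$ consists of the endpoints of one coboundary, so it has bounded diameter, and $H_e$ is compact and open. Lemma~\ref{l:cut} gives an assembly.

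Apart from a finite set, $Y_v$ lies on one side of each cut in the family. So it accumulates at no more than one end of $X$. A path between points of $Y_v$ can be pushed into $X_v$ by shortcutting its excursions inside the sets $Y_e$, and the new path stays in a bounded neighborhood of the old one. Thus distinct ends of $X_v$ give distinct ends of $X$. Hence $\Lambda_v$ has at most one end.

It remains to reduce $S$. Suppose that $e$ has endpoints $u,v$ in different orbits and that $H_e=H_u$. Collapse the orbit of $e$. The graph $X_u$ has bounded diameter. Delete its translates, and whenever a remaining representative bridge has an endpoint in $hX_u$, move that endpoint to $hq_e\in hX_v$. This gives an assembly over the collapsed tree that is boundedly close to the old one. There are boundedly many orbits of edges, so boundedly many collapses suffice.
\end{proof}

\begin{theorem}\label{t:factor}
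Suppose that $H$ has a finitely generated dense subgroup. Then any two non-elementary good models for $H$ are joined by a bounded chain.
\end{theorem}

\begin{proof}
By Proposition~\ref{p:one} we may assume that $\Lambda$ has infinitely many ends. Replace the models by assemblies over trees $S$ and $S'$ as in Lemma~\ref{l:ends}. Let $D$ be a finitely generated dense subgroup containing $\Lambda$. Stabilizers are open, so $D$ and $H$ have the same orbits on these trees, and each $D$-stabilizer is dense in the corresponding $H$-stabilizer.

For a vertex $v$ of $S$, the group $\Lambda_v$ has at most one end and acts on $S'$ with finite edge stabilizers. So it fixes a vertex. It is cocompact in $H_v$, so $H_v$ fixes a vertex of $S'$ too. By symmetry, the $D$-trees $S$ and $S'$ have the same elliptic subgroups. That is, they lie in one deformation space. They are reduced, and they are irreducible because $\Lambda$ has infinitely many ends.

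This deformation space is non-ascending. Indeed, suppose that a tree in it has a strict ascending loop. The edge group $J$ of the loop fixes a ray and is properly contained in a conjugate of itself. There are equivariant maps between that tree and $S$ in both directions, and they are surjective quasi-isometries. Hence $J$ contains one edge group of the $D$-tree $S$ and is contained in another. So its closure $\bar J$ is compact and open, and $J=D\cap\bar J$. Then $\bar J$ is properly contained in a conjugate of itself, contradicting the invariance of $\mu$.

In a non-ascending deformation space, any two reduced trees are connected by finitely many slides \cite[Theorem 7.2]{GL}. In a slide, edges $e$ and $f$ in different orbits share an endpoint $u$, and $D_e\subset D_f$. That endpoint of $e$ is moved equivariantly to the other endpoint of $f$. Taking closures gives $H_e\subset H_f$, so the slide is $H$-equivariant. It changes no vertex or edge stabilizer.

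We follow the slides with assemblies, keeping the vertex models unchanged. They remain admissible, with the same constant, because edge groups are compact. Before a slide, use Lemma~\ref{l:assembly} to move the attaching vertex of $e$ in $X_u$ to an attaching vertex $p_f\in X_u$ of $f$. This is allowed since $H_e\subset H_f$. Then replace it by the other end $q_f$ of that bridge. The result is an assembly over the new tree, and the identity on vertices is $2$-bi-Lipschitz. As before, we reset the attaching vertices after each step, so constants do not accumulate.

We now have two assemblies over $S'$. If $H_v$ is compact, its two models have bounded diameter and are boundedly close. Otherwise Proposition~\ref{p:one}, applied to $H_v$ and $\Lambda_v$, joins them by a bounded chain. The terms of this chain are good and admissible by Lemma~\ref{l:basic}. Lemma~\ref{l:assembly} completes the proof.
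\end{proof}

\section{Proof of the Main Theorem}\label{s:final}

\subsection{Non-elementary factors}

Call an action of a group $Q$ on $X=X_1\times\dots\times X_k$ a \emph{bounded product action} if it respects the product structure, the $X_i$ are non-elementary and hyperbolic, and the following are bounded: $k$, the hyperbolicity constants, the valences, the number of vertex orbits and the orders of vertex stabilizers. Let $Q^0$ be the subgroup that does not permute the factors. It has bounded index.

Let $\Lambda_i$ be the stabilizer in $Q^0$ of a vertex $y$ of $\prod_{j\ne i}X_j$. Two vertices of $X_i\times\{y\}$ in the same $Q^0$-orbit are in the same $\Lambda_i$-orbit. So $\Lambda_i$ acts geometrically on $X_i$, with boundedly many orbits and stabilizers of bounded order.

We note two facts. First, \emph{finite subgroups of $Q$ have bounded order}, since a finite subgroup of $Q^0$ has an orbit of bounded diameter in each factor. Second, \emph{a normal abelian subgroup $N$ of $Q$ is finite}. Indeed, the limit set of $N\cap Q^0$ in $\partial X_i$ has at most two points and is invariant under the non-elementary group $\Lambda_i$. So it is empty, and $N\cap Q^0$ has finite orbits in $X$.

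\begin{proposition}\label{p:product}
Given bounded product actions of $Q$ on $X$ and $X'$, any markings $A(X,x)$ and $A(X',x')$ are joined by a bounded chain.
\end{proposition}

\begin{proof}
There is a coarsely equivariant quasi-isometry $X\to X'$. By \cite[Theorem B]{KKL}, the two products have the same number of factors and, after reindexing, this map is at finite distance from a product of quasi-isometries $X_i\to X_i'$. We need no estimate on its constants. It follows that $Q$ permutes the two sets of factors in the same way. It also follows that a subgroup of the stabilizer $Q_i$ of the index $i$ has finite orbits on $X_i$ if and only if it has finite orbits on $X_i'$.

Let $H_i$ be the closure of the image of $Q_i$ in $\Aut(X_i)\times\Aut(X_i')$. By what was just said, both $X_i$ and $X_i'$ are models for $H_i$. The image of $\Lambda_i$ is a cocompact lattice, so $H_i$ is unimodular. Normalize Haar measure so that one vertex stabilizer of $X_i$ has measure one. The measures of stabilizers of adjacent vertices have bounded ratio, and there are boundedly many orbits. Thus $X_i$ is a good model. The lattice has bounded covolume by \eqref{e:covol}, and its finite subgroups have bounded order. So the assumptions of Section~\ref{s:models} hold.

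A vertex stabilizer of either graph has an orbit of bounded diameter in the other. Hence a subgroup of bounded index in it fixes a vertex of the other graph. The vertex stabilizers of $X_i'$ therefore have measure bounded above and below, and $X_i'$ is good as well. Theorem~\ref{t:factor} joins $X_i$ to $X_i'$ by a bounded chain of models for $H_i$.

Choose such a chain for one index $i$ in each $Q$-orbit, and transport it to the other indices in that orbit. Explicitly, a model $Y_i$ gives the $Q$-graph
\[
\prod_{gQ_i\in Q/Q_i}\bigl(gQ_i\times_{Q_i}Y_i\bigr).
\]
Changing one orbit of factors at a time gives a sequence of $Q$-graphs $Y=\prod_iY_i$ from $X$ to $X'$. Products of correspondences show that consecutive terms are boundedly close. Each $Y$ has bounded valence and is boundedly simply connected.

The map $Q^0\to\prod_iH_i$ has finite kernel. Its image is a cocompact lattice, of bounded covolume by \eqref{e:covol} applied to $X$. So the vertex stabilizers of $Q$ on $Y$ are finite, and hence of bounded order. Applying \eqref{e:covol} to $Y$ now bounds the number of orbits of vertices. Lemma~\ref{l:marking} gives the chain of markings.
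\end{proof}

\subsection{Flat factors}

\begin{proof}[Proof of Theorem~\ref{t:main2}]
Let $A$ and $A'$ be markings of $G$ with frames $(L,c,X)$ and $(L',c',X')$. The image of $L'$ in $G/L$ is normal and abelian, so it has bounded order. The same holds with $L$ and $L'$ exchanged. Thus $M=L\cap L'$ has bounded index in both. The group $Q=G/M$ has bounded product actions on $X$ and $X'$. The images $\bar A$ and $\bar A'$ in $Q$ have bounded size, and are boundedly close to markings $A(X,x)$ and $A(X',x')$. By Proposition~\ref{p:product} they are joined by a bounded chain. If $M$ is trivial we are done.

In general, consider triples $(B,\bar E,b)$ of the following kind:
\begin{itemize}
\item $B$ is a basis of $M$ in which $G$ acts by matrices with bounded entries;
\item $\bar E$ is a marking of $Q$ of bounded size; and
\item $b\colon G\to M\otimes\Q$ is the identity on $M$ and satisfies $b(gh)=b(g)+g\cdot b(h)$.
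\end{itemize}
A marking \emph{adapted} to the triple consists of $B$ and a lift $E$ of $\bar E$ such that $b(E)$ has bounded coordinates in $B$. Such lifts exist, since we may put the coordinates in $[0,1)$.

A word of bounded length in an adapted marking has bounded $b$-value. If it represents an element of $M$, that element therefore has bounded $B$-length. This has two consequences. First, adapted markings have bounded size, by the usual presentation of an extension. Second, markings adapted to $(B,\bar E,b)$ and $(B^*,\bar E^*,b)$ are boundedly close whenever $B,B^*$ are boundedly close and $\bar E,\bar E^*$ are boundedly close.

Since $M$ has bounded index in $L$, it has a basis $B$ with bounded coordinates in the basis of $L$. The marking $(B,A)$ is boundedly close to $A$ and is adapted to $(B,\bar A,c)$. Likewise $A'$ is boundedly close to a marking adapted to some $(B',\bar A',c')$. We change the three entries in turn.

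The chain in $Q$ changes $\bar A$ to $\bar A'$.

To change $B$ to $B'$, list the finite image of $G$ in $\Aut(M)$ in a fixed order. Each of the two bases turns this list into a tuple of bounded integer matrices. One can decide simultaneous conjugacy in $GL_r(\Z)$ and compute generators for the centralizer of a tuple \cite{GS}. The proof of Lemma~\ref{l:relative}, with this result in place of (H2), gives a sequence of bases from $B$ to $B'$ in which consecutive terms are boundedly close and the matrices stay bounded.

Finally, put $b_t=(1-t)c+tc'$ for rational $t\in[0,1]$. The difference $c'-c$ is constant on cosets of $M$. If $t$ increases in small enough steps, then at each step the coordinates of $b_t$ change by less than one on every lift of $\bar A'$. The lifts with coordinates in $[0,1)$ then change by elements of bounded $B'$-length. This completes the chain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
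The algorithm of Section~\ref{s:alg} terminates by Proposition~\ref{p:find}, and a positive answer is correct. Conversely, suppose that the groups are isomorphic, and identify them. By Theorem~\ref{t:main2} and Lemma~\ref{l:pigeon}, some automorphic image of $A'$ is $N$-close to $A$. So Step~3 finds an isomorphism.

For the second statement, let $A$ have a frame of size at most $n$, and let $\alpha\in\Aut(G)$. Then $\alpha(A)$ also has such a frame, so there is a bounded chain $A=A_0,\dots,A_m=\alpha(A)$. By Lemma~\ref{l:pigeon} there are automorphisms $\beta_t$ with $\beta_t(A)$ boundedly close to $A_t$. We may take $\beta_0=1$ and $\beta_m=\alpha$. Each $\beta_t^{-1}\beta_{t+1}$ takes $A$ to a marking boundedly close to $A$, and their product is $\alpha$. The bound does not depend on $\alpha$. The finitely many automorphisms satisfying it therefore generate $\Aut(G)$, and they can be listed as in Step~3.
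\end{proof}

The method leaves two natural cases open.

\begin{question}
Is the isomorphism problem solvable for fundamental groups of all finite non-positively curved square complexes?
\end{question}

\begin{question}
Is it solvable for all groups quasi-isometric to a direct product of non-elementary hyperbolic groups?
\end{question}

By Margolis \cite{Ma}, a group as in the second question acts geometrically on a product of hyperbolic graphs and rank one symmetric spaces. When its projection to the Lie factors is not discrete, our construction of the lattices $\Lambda_i$ is not available.

\appendix
\section{Bookkeeping}

Here we prove Proposition~\ref{p:find}. Groups in $\C$ act geometrically on Helly graphs \cite[Section 6]{Ma}, and so are biautomatic \cite{CCGHO}. There is a procedure that finds an automatic structure from a presentation whenever one exists \cite[Chapter 5]{ECH}. This solves the word problem uniformly in $\C$.

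\begin{lemma}\label{l:exists}
Every marking of a group $G\in\C$ has a frame of some size.
\end{lemma}

\begin{proof}
Each factor admits a geometric action, by the construction of the $\Lambda_i$. So it is finite, two-ended or non-elementary. Discard the finite factors, and let $X$ be the product of the non-elementary ones. The automorphism group of a two-ended factor maps onto $\Z$ or $D_\infty$ with compact kernel. We may therefore replace these factors, equivariantly, by lines. Then $G$ acts geometrically on $X\times\Z^r$, where $\Z^r$ is the standard grid. Let $\rho$ be the action on the grid.

The kernel $K$ of $\rho$ acts geometrically on $X$. The stabilizer $V$ of a vertex $x\in X$ acts geometrically on the grid. Choose $R$ so large that the $K$-translates of the $R$-ball about $x$ cover $X$, and that the finite set $\{g\in K: d(x,gx)\le R\}$ generates $K$. The group $V$ permutes this set by conjugation. So a finite index subgroup of $V$ centralizes $K$ and fixes the ball pointwise. Such a subgroup acts trivially on $X$.

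Thus the kernel of the action of $G$ on $X$ has finite index in $V$, and is virtually $\Z^r$. It has a characteristic subgroup $L\cong\Z^r$ of finite index that acts on the grid by translations. The quotient $G/L$ acts geometrically on $X$. Identify $\Q^r$ with $L\otimes\Q$, and let $c$ be the translation part of $\rho$. The linear part of $\rho$ has finite image.
\end{proof}

\begin{lemma}\label{l:search}
There is a procedure which, given a finite presentation of a group $Q$, halts if and only if $Q$ acts geometrically on a product of non-elementary hyperbolic graphs, respecting the product structure. When it halts, it outputs bounds as in part (3) of the definition of a frame.
\end{lemma}

\begin{proof}
First search for an automatic structure, which solves the word problem. A geometric $Q$-graph $Z$ is described by finitely many finite subgroups, whose cosets are the vertices, and finitely many edges representing the orbits of edges. Enumerate these descriptions, together with actions of $Q$ on sets of colors $\{1,\dots,k\}$ and equivariant colorings of the edges. Any ball in $Z$ can be constructed. For each $\ell$, consider the following conditions.
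\begin{enumerate}
\item Any two edges of different colors at a vertex lie in a unique $4$-cycle with alternating colors, called a \emph{square}. Completing squares then transports, across an edge of color $j$, any path that avoids the color $j$.
\item Transport takes squares to squares, and takes one-colored loops of length at most $\ell$ to loops.
\item $Z$ is connected, and becomes simply connected when the squares and the one-colored loops of length at most $\ell$ are filled.
\end{enumerate}
The first two conditions are decidable. The third can be verified when it holds. One first finds paths joining a base vertex to the orbit representatives and to its translates by the generators. The presentation then gives an $\ell'$ such that $Z$ is $\ell'$-simply connected, and one searches for fillings of the finitely many orbits of loops of length at most $\ell'$.

A product of hyperbolic graphs satisfies these conditions for large $\ell$. Conversely, suppose that they hold. Let $Z_i$ be the $1$-skeleton of the universal cover of the filled component of color $i$ through the base vertex. By (1) and (2), based paths $p_i$ in the $Z_i$ extend uniquely, by completing squares, to a map of the grid $p_1\times\dots\times p_k$ into $Z$. By (2), the image of the far corner depends only on the endpoints of the $p_i$. This defines a color-preserving covering $\prod_iZ_i\to Z$ under which all filled loops lift. By (3) it is an isomorphism. Since $Q$ permutes the colors, it respects the product structure.

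The stabilizer of a component of color $i$ acts geometrically on that component, which is $\ell$-simply connected. A presentation of the stabilizer can therefore be computed, as in Lemma~\ref{l:marking}. Run Papasoglu's procedure on it, and check that the group is neither finite nor two-ended. This certifies that $Z_i$ is non-elementary and hyperbolic, and gives a hyperbolicity constant. The remaining bounds can be read from the description of $Z$ using the word problem. Run all of these searches in parallel.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:find}]
Enumerate tuples $B$ of $r$ words, together with assignments to the generators of affine maps of $\Q^r$ whose linear parts lie in $GL_r(\Z)$. For each choice, try to verify the following:
\begin{itemize}
\item the affine maps satisfy the relators, and their linear parts generate a finite group;
\item the entries of $B$ act as the unit translations; and
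\item in $G$, the entries of $B$ commute, and the generators and their inverses conjugate them according to the linear parts.
\end{itemize}
If these hold, then $B$ is a basis of a normal subgroup $L\cong\Z^r$, and the translation part of the action is a map $c$ as in the definition of a frame. In that case run Lemma~\ref{l:search} on $G/L$. Carry out these searches in parallel. By Lemma~\ref{l:exists} one of them succeeds, and its data give $n$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Ab} H. Abels, \emph{Specker-Kompaktifizierungen von lokal kompakten topologischen Gruppen}, Math. Z. 135 (1974).

\bibitem{Ba} B. Barrett, \emph{Computing JSJ decompositions of hyperbolic groups}, J. Topol. 11 (2018).

\bibitem{BBMS} G. Baumslag, M. R. Bridson, C. F. Miller III, H. Short, \emph{Fibre products, non-positive curvature, and decision problems}, Comment. Math. Helv. 75 (2000).

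\bibitem{Bo} B. H. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).

\bibitem{BH} M. R. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer (1999).

\bibitem{BM} M. Burger, S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000).

\bibitem{BMZ} M. Burger, S. Mozes, R. J. Zimmer, \emph{Linear representations and arithmeticity of lattices in products of trees}, in: Essays in geometric group theory, Ramanujan Math. Soc. (2009).

\bibitem{CM} P.-E. Caprace, N. Monod, \emph{Isometry groups of non-positively curved spaces: discrete subgroups}, J. Topol. 2 (2009).

\bibitem{CJ} A. Casson, D. Jungreis, \emph{Convergence groups and Seifert fibered $3$-manifolds}, Invent. Math. 118 (1994).

\bibitem{CCGHO} J. Chalopin, V. Chepoi, A. Genevois, H. Hirai, D. Osajda, \emph{Helly groups}, arXiv:2002.06895.

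\bibitem{DGr1} F. Dahmani, D. Groves, \emph{Detecting free splittings in relatively hyperbolic groups}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem{DGr2} F. Dahmani, D. Groves, \emph{The isomorphism problem for toral relatively hyperbolic groups}, Publ. Math. IH\'ES 107 (2008).

\bibitem{DG} F. Dahmani, V. Guirardel, \emph{The isomorphism problem for all hyperbolic groups}, Geom. Funct. Anal. 21 (2011).

\bibitem{DF} G.-A. Diao, M. Feighn, \emph{The Grushko decomposition of a finite graph of finite rank free groups: an algorithm}, Geom. Topol. 9 (2005).

\bibitem{DD} W. Dicks, M. J. Dunwoody, \emph{Groups acting on graphs}, Cambridge University Press (1989).

\bibitem{ECH} D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson, W. P. Thurston, \emph{Word processing in groups}, Jones and Bartlett (1992).

\bibitem{Fo} M. Forester, \emph{Splittings of generalized Baumslag--Solitar groups}, Geom. Dedicata 121 (2006).

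\bibitem{Ga} D. Gabai, \emph{Convergence groups are Fuchsian groups}, Ann. of Math. 136 (1992).

\bibitem{GS} F. Grunewald, D. Segal, \emph{Some general algorithms. I: Arithmetic groups}, Ann. of Math. 112 (1980).

\bibitem{GL} V. Guirardel, G. Levitt, \emph{Deformation spaces of trees}, Groups Geom. Dyn. 1 (2007).

\bibitem{Ka} I. Kapovich, \emph{Detecting quasiconvexity: algorithmic aspects}, in: Geometric and computational perspectives on infinite groups, Amer. Math. Soc. (1996).

\bibitem{KKL} M. Kapovich, B. Kleiner, B. Leeb, \emph{Quasi-isometries and the de Rham decomposition}, Topology 37 (1998).

\bibitem{Ma} A. Margolis, \emph{Discretisable quasi-actions I: Topological completions and hyperbolicity}, arXiv:2207.04401.

\bibitem{Mi} C. F. Miller III, \emph{On group-theoretic decision problems and their classification}, Princeton University Press (1971).

\bibitem{Pa} P. Papasoglu, \emph{An algorithm detecting hyperbolic groups}, in: Geometric and computational perspectives on infinite groups, Amer. Math. Soc. (1996).

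\bibitem{Se} Z. Sela, \emph{The isomorphism problem for hyperbolic groups I}, Ann. of Math. 141 (1995).

\bibitem{Tu} P. Tukia, \emph{Homeomorphic conjugates of Fuchsian groups}, J. Reine Angew. Math. 391 (1988).

\bibitem{Wi} D. T. Wise, \emph{Complete square complexes}, Comment. Math. Helv. 82 (2007).

\end{thebibliography}

\end{document}
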